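\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Norm}[1]{\|#1\|}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The Golomb--Welch conjecture\\ in large dimensions and for radius two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Can $\ZZ^n$ be tiled by translates of the $\ell^1$ ball of radius $r$? Golomb and Welch conjectured that this never happens when $n\ge3$ and $r\ge2$. We prove the conjecture for all sufficiently large $n$, simultaneously for all radii. This leaves only finitely many pairs $(n,r)$ undecided. For $r=2$ we prove it in every dimension. The tilings need not be lattice tilings or periodic. We use a variance inequality, akin to the packing bound of Kolountzakis and R\'ev\'esz for positive definite functions, and sharpen it by means of a congruence that every such tiling must satisfy.
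\end{abstract}

\section{Introduction}

\subsection{A problem of Golomb and Welch}

For $u\in\ZZ^n$ put $\Norm u=\sum|u_i|$. Let $B_k=\{\Norm u\le k\}$ and $S_k=\{\Norm u=k\}$.

\begin{definition}
A set $C\subseteq\ZZ^n$ is a \emph{perfect (Lee) code of radius $r$} if the balls $c+B_r$, $c\in C$, partition $\ZZ^n$. Its elements are called \emph{codewords}.
\end{definition}

Golomb and Welch \cite{GW} constructed such codes for $r=1$ and for $n\le2$, and made the following conjecture.
\begin{quotation}
There is no perfect code of radius $r$ in $\ZZ^n$ if $n\ge3$ and $r\ge2$.
\end{quotation}
A perfect $r$-error-correcting code for the Lee metric on $\ZZ_q^n$, $q\ge2r+1$, lifts to a periodic perfect code in $\ZZ^n$. So the conjecture covers these finite codes as well.

\subsection{Previous work}

The survey \cite{HK} describes the history of the problem. The results we know of are of three kinds.

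\emph{Small dimension.} Horak \cite{H1} proved the conjecture for $3\le n\le5$ and all $r\ge2$, after earlier work on $n=3$ \cite{GMP} and $n=4$ \cite{Sp}. He also settled $(n,r)=(6,2)$ \cite{H2}.

\emph{Large radius.} It is shown in \cite{GW} that for each $n\ge3$ only finitely many radii are possible. Post \cite{Po} excluded radii above roughly $n/\sqrt2$. For large $n$, Lepist\"o \cite{Le} excluded those above roughly $\sqrt{2.1n}$. Both worked with periodic codes, a restriction removed in \cite{HK}.

\emph{Small radius.} Kim \cite{Ki} treated $r=2$ when $2n^2+2n+1$ is a prime satisfying a further condition. Most other results concern codes which are lattices. Leung and Zhou \cite{LZ} proved that no lattice is a perfect code of radius $2$ when $n\ge3$. For larger radii there are arithmetic criteria that exclude lattices in certain dimensions, see e.g.\ \cite{ZG}.

To our knowledge, there was no radius $r\ge2$ for which the conjecture was known in all large dimensions.

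\subsection{New results}

\begin{theorem}\label{th:main}
There is an absolute constant $n_0$ such that for $n\ge n_0$ and every $r\ge2$ there is no perfect code of radius $r$ in $\ZZ^n$.
\end{theorem}

Together with the result of \cite{GW} quoted above this gives the following.

\begin{corollary}
The Golomb--Welch conjecture holds for all but finitely many pairs $(n,r)$.
\end{corollary}

We have not computed $n_0$, and we do not decide the remaining pairs with $r\ge3$. For the smallest radius the answer is complete.

\begin{theorem}\label{th:two}
For no $n\ge3$ is there a perfect code of radius $2$ in $\ZZ^n$.
\end{theorem}

Our variance inequality resembles the bound of Kolountzakis and R\'ev\'esz \cite[Theorems 2 and 3]{KR} for Tur\'an's extremal problem. They pair a positive definite function supported in $\Omega$ with the autocorrelation of a set $C$ whose nonzero differences avoid $\Omega$, so that only the origin contributes. For a function of the form $\varphi*\widetilde\varphi$, their bound says that $\varphi*\one_C$ has nonnegative variance.

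For a perfect code we have $\Omega=B_{2r}$. We use a function $\varphi*\widetilde\varphi$ whose support extends two layers beyond $\Omega$. We choose $\varphi$ so that, on the boundaries of the tiles, $\varphi*\one_C$ lies in a single residue class modulo $r+1$. This gives lower bounds for its variance and for certain conditional means. On the other hand, the tiling equations determine the contribution of the two extra layers accurately enough to contradict these bounds.

Radii $r\ge20\sqrt n$ are disposed of in \S\ref{sec:large}. The main work is in \S\ref{sec:small}, which covers $3\le r\le20\sqrt n$. Theorem \ref{th:two} is proved independently in \S\ref{sec:two}, where we carry the method of \cite{LZ} over from lattices to arbitrary codes.

\section{Preliminaries}

\subsection{Types and excess}

Throughout, $m=2n$ is the number of unit vectors $\eps\in S_1$, and $N=|B_r|$, an odd number.

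The \emph{parts} of $u\in\ZZ^n$ are the absolute values of its nonzero coordinates. Their multiset is the \emph{type} of $u$, and their number is $s(u)$. The \emph{excess} of $u$ is
$$d(u)=\Norm u-s(u).$$

A sign pattern $\tau\in\{0,\pm1\}^n$ with $j\ge1$ nonzero entries is shared by $\binom{k-1}{j-1}$ vectors of norm $k\ge1$. Since $(k+1-j)\binom k{j-1}=k\binom{k-1}{j-1}$, we have
\begin{equation}\label{pattern}
\sum_{b\in S_{k+1},\ \sgn b=\tau}d(b)=k\,|\{b\in S_k:\ \sgn b=\tau\}|.
\end{equation}
Consequently, for every function $F$,
\begin{equation}\label{shift}
\sum_{b\in S_{k+1}}d(b)F(d(b))=k\sum_{b\in S_k}F(d(b)+1).
\end{equation}

\subsection{Tilings and their autocorrelation}

The perfect codes of radius $r$ form a compact subset of $\{0,1\}^{\ZZ^n}$. It is invariant under translations and under signed permutations of the coordinates. If it is nonempty, it carries a probability measure invariant under all these maps: average over large cubes and over the signed permutations, and take a weak limit.

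From now on $C$ is a random perfect code with such an invariant law, and $f=\one_C$. Events of probability zero are ignored. Taking expectations in $\sum_{b\in B_r}f(x+b)=1$ gives $\PP(0\in C)=1/N$. The \emph{autocorrelation}
$$\gamma(u)=\PP(u\in C\mid 0\in C)$$
depends only on the type of $u$. We have $\gamma(0)=1$ and
\begin{equation}\label{gamma}
\gamma(u)=0\quad(0<\Norm u\le2r),\qquad \sum_{b\in B_r}\gamma(v+b)=1\quad(v\in\ZZ^n).
\end{equation}

A finitely supported function $\varphi$ acts on $f$ by $(\varphi f)(x)=\sum_b\varphi(b)f(x+b)$. For a stationary random function $F$ write $[F]=N\,\EE F(0)$. Then
\begin{equation}\label{pairing}
[\varphi f]=\sum_b\varphi(b),\qquad [\varphi f\cdot\psi f]=\sum_{b,b'}\varphi(b)\psi(b')\gamma(b-b').
\end{equation}
The second formula resembles the pairing of \cite{KR}.

\subsection{Dilations}

We need a form of the well-known dilation lemma for tilings (see \cite{Ti,HK}).

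\begin{lemma}\label{lem:dil}
If $k\ge1$ is prime to $N$, then $\sum_{b\in B_r}f(x+kb)=1$ for all $x$. In particular, $\sum_{b\in B_r}\gamma(v+kb)=1$ for all $v$, and $\{x:kx\in C\}$ is an invariant random perfect code with autocorrelation $\gamma(k\,\cdot)$.
\end{lemma}

\begin{proof}
Suppose the claim holds for $k$, and let $p\nmid N$ be prime. Put $AF=\sum_{b\in B_r}F(\cdot+kb)$. Then
$$\sum_{b\in B_r}f(\cdot+pkb)\equiv A^pf=N^{p-1}\equiv1\pmod p.$$
The sum on the left is therefore at least $1$. Its expectation is $1$, so it equals $1$.
\end{proof}

\section{Non-existence from packing}\label{sec:large}

The next statement is weaker than what is known \cite{Le,HK}. We include a short proof along the lines of the Elias bound.

\begin{proposition}\label{prop:large}
If $n$ is large and $r\ge20\sqrt n$, there is no perfect code of radius $r$ in $\ZZ^n$.
\end{proposition}

\begin{proof}
Let $L=\lceil r/n\rceil$, $R=r+5L$ and $A(b)=\{\eps\in S_1: b\cdot\eps\ge L\}$. Suppose that distinct codewords $c,c'$ lie in $x+B_R$, and that $A(c-x)$ and $A(c'-x)$ share $t$ elements. Then $2r+1\le2R-2tL$, so $t\le4$.

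Hence any $M$ of the sets $A(c-x)$ have total size at most $2n+2M(M-1)$. Taking $M=\lfloor\sqrt n\rfloor+1$ shows that at most $\sqrt n$ of them are larger than $4\sqrt n$. These large sets therefore have total size at most $4n$. By \eqref{pairing},
\begin{equation}\label{elias}
4n|B_r|\ge\sum_{b\in B_R}\bigl(|A(b)|-4\sqrt n\bigr)\ge n|B_{R-L}|-4\sqrt n\,|B_R|.
\end{equation}

Differentiating $\sum|S_j|t^j=(1+t)^n(1-t)^{-n}$ gives
$$(j+1)|S_{j+1}|=2n(|S_j|+|S_{j-2}|+\cdots).$$
As $|S_j|$ is nondecreasing, it follows that
$$1+\frac n{j+1}\le\frac{|B_{j+1}|}{|B_j|}\le1+\frac{2n}{j+1}.$$
The upper bound gives $|B_R|/|B_{R-L}|\le\max(1+\sqrt n/10,\,e^4)\le\sqrt n/8$. So \eqref{elias} yields $|B_{R-L}|\le8|B_r|$. But $R\le(n+5)L$, and the lower bound gives
$$|B_{R-L}|/|B_r|\ge(1+n/R)^{4L}\ge\Bigl(1+\frac n{n+5}\Bigr)^4>8.\qedhere$$
\end{proof}

\section{Non-existence from a congruence}\label{sec:small}

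Suppose that perfect codes exist for a sequence of pairs $(n,r)$ with $n\to\infty$ and $3\le r\le20\sqrt n$. Passing to a subsequence, we assume that \emph{either $r$ is fixed or $r\to\infty$}. The symbols $O$, $o$, $\ll$, $\asymp$ refer to this sequence. Put
$$\sigma=r^2/m\le200,\qquad P_k=m^k/k!.$$

\subsection{The congruence}

Let $\partial$ be the set of points at distance exactly $r$ from $C$. Codewords are at least $2r+1$ apart, so $C+(S_r\cup S_{r+1})\subseteq\partial$. Define
$$Z(x)=\sum_{b\in S_r\cup S_{r+1}}d(b)f(x+b),\qquad z(v)=\EE(Z(v)\mid0\in C).$$
Thus $Z$ vanishes outside $\partial$. Let $a\in\{0,\dots,r\}$ be given by $a\equiv-m\pmod{r+1}$.

The next count is an analogue of the divisibility argument in Johnson's bound for binary codes.

\begin{lemma}\label{lem:cong}
On $\partial$ we have $Z\equiv r+a\pmod{r+1}$. Consequently:
\begin{enumerate}
\item[(i)] $z(v)\ge r+a$ whenever $\Norm v=r+1$ and $d(v)=a$;
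\item[(ii)] $Q:=(Z-r-a)(Z-a+1)\ge0$ on $\partial$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x\in\partial$. There is one codeword at distance $r$ from $x$, and there are, say, $w$ at distance $r+1$. The balls about these codewords cover each of the $m$ neighbours of $x$ exactly once. The ball about $c$ covers $s(c-x)$ of them. Hence $m=r+(r+1)w-Z(x)$, which is the congruence.

In (i), $0\in C$ implies $Z(v)\ge a$, and the congruence improves this to $Z(v)\ge r+a$. The factors in (ii) are consecutive multiples of $r+1$.
\end{proof}

\subsection{Upper bounds for the autocorrelation}

Let $E_k(v)$ be the set of $b\in S_k$ with $b_iv_i\ge0$ for all $i$. It depends only on $\sgn v$. We have $\Norm{v+b}=\Norm v+k$ for $b\in E_k(v)$, and $\Norm{v+b}\le\Norm v+k-2$ for the other $b\in S_k$. So \eqref{gamma} gives
\begin{align}
\sum_{b\in E_r(v)}\gamma(v+b)&=1&&(\Norm v=r+1),\label{t1}\\
\sum_{b\in E_r(v)}\gamma(v+b)&=1-\pi(v)&&(\Norm v=r+2),\label{t2}
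\end{align}
where
$$\pi(v)=\sum_{b\in E_{r-1}(v)}\gamma(v+b).$$

Let $s=s(v)\le r+2$ and $k\in\{r-1,r\}$. A vector $b\in E_k(v)$ with $d(v+b)=d(v)+j$ is built in two steps. First put $\pm1$ on $k-j$ coordinates outside the support of $v$. Then distribute $j$ \emph{surplus units} among the $s+k-j$ occupied coordinates. The number of such $b$ is thus
\begin{equation}\label{count}
N_{k,j}=2^{k-j}\binom{n-s}{k-j}\binom{k+s-1}{j}\le P_k\frac{(3\sigma)^j}{j!}.
\end{equation}
Also $N_{k,0}\gg P_k$, since $\sigma$ is bounded. The case $v=0$ shows that $|S_r|\asymp P_r$.

\begin{lemma}\label{lem:apriori}
Let $\Norm u\le2r+2$ and $0\le t\le r$. Suppose that $u$ has $t$ parts with sum at most $r$, or $t$ parts equal to $2$. Then $\gamma(u)\ll1/P_t$.
\end{lemma}

\begin{proof}
Delete these parts from $u$, obtaining $v$. Then $v+B_r$, respectively $\{v+2b:b\in B_r\}$, contains at least $2^t\binom{n-2r-2}{t}\gg P_t$ vectors of the same type as $u$. Now use \eqref{gamma}, respectively Lemma \ref{lem:dil}.
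\end{proof}

On the two layers just outside $B_{2r}$ we normalize $\gamma$ by
$$\Gamma(u)=P_k\gamma(u)\qquad(\Norm u=r+2+k,\quad k\in\{r-1,r\}).$$
Put $D=\lfloor r/2\rfloor+1$ and $\theta=400/\sigma\ge2$. Let $K=D$ if $r$ is fixed, and $K=\lfloor\sqrt r\rfloor$ if $r\to\infty$. Define the weight
$$\omega(\delta)=\theta^{\delta-K}r^{(\delta-D)_+}.$$

We claim that
\begin{equation}\label{base}
\Gamma(u)\ll\omega(d(u))\qquad\text{if }d(u)\ge K.
\end{equation}
Indeed, let $q=\lceil r/2\rceil+1$ and $t=\min(k,s(u)-q)=k-(d(u)-D)_+$. Replace $t$ by $0$ if it is negative. The $t$ smallest parts of $u$ have sum at most $k$: either they all equal $1$, or at least $q$ other parts are at least $2$. Lemma \ref{lem:apriori} and the inequality $k!/t!\ge(k/e)^{k-t}$ now give
$$\Gamma(u)\ll P_k/P_t\le(5m/r)^{k-t}\le(r\theta)^{(d(u)-D)_+},$$
which implies \eqref{base}.

For $\delta\le K$ and fixed $\lambda>0$ we also have
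\begin{equation}\label{tail}
\sum_{j\ge J}\frac{(\lambda\sigma)^j}{j!}\,\frac{\omega(\delta+j)}{\omega(\delta)}\le\sum_{j\ge J}\frac{(400\lambda)^j}{j!}+r^{K-D}e^{400\lambda r}.
\end{equation}
The last term is constant if $r$ is fixed, and tends to $0$ if $r\to\infty$.

\subsection{The autocorrelation is almost a function of the excess}

Let $\Delta_k(\delta)$ be the maximum of $|\Gamma(u)-\Gamma(u')|$ over all $u,u'$ of norm $r+2+k$ and excess $\delta$. It is zero if there are no such vectors. Put $\Delta=\max(\Delta_{r-1},\Delta_r)$ and
$$R_\lambda(\delta)=\sum_{j\ge0}\frac{(\lambda\sigma)^j}{j!}\Delta(\delta+j).$$
For $r\in\{3,4\}$ we shall also consider the condition
\begin{equation}\label{H}
\gamma(u)=o(m^{3-s(u)})\quad\text{whenever }\Norm u\in\{2r+1,2r+2\},\ s(u)\le r+2.\tag{H}
\end{equation}

\begin{proposition}\label{prop:osc}
For $\delta\le K$ and fixed $\lambda$ we have $R_\lambda(\delta)\ll\theta^{\delta-K}$. If $r\in\{3,4\}$ and \eqref{H} holds, then $R_\lambda(\delta)=o(\theta^{\delta-K})$.
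\end{proposition}

\begin{proof}
By \eqref{tail} it suffices to prove $\Delta_k\ll\omega$, respectively $\Delta_k=o(\omega)$. We do this first for $k=r-1$ and then for $k=r$.

Let $u,u'$ have norm $r+2+k$ and excess $\delta$, where either $\delta<D$, or $\delta=D$ and $k=r$. Each has at least $\Norm u-2\delta\ge r$ parts equal to $1$. Delete $r$ such parts from each, obtaining $v$ and $v'$. By symmetry we may assume that $\sgn v=\sgn v'$. Subtracting the equations \eqref{t1} or \eqref{t2} for $v$ and $v'$, and using \eqref{count}, we get
\begin{equation}\label{diff}
\frac1{N_{r,0}}\sum_{b\in E_r(v)}\bigl(\Gamma(v+b)-\Gamma(v'+b)\bigr)=
\begin{cases}0,&k=r-1,\\[2pt]
O\Bigl(\sum_j\frac{(3\sigma)^j}{j!}\Delta_{r-1}(\delta+j)\Bigr),&k=r.\end{cases}
\end{equation}
The $N_{r,0}$ terms without surplus units all equal $\Gamma(u)-\Gamma(u')$. A term with $j$ surplus units is at most $\Delta_k(\delta+j)$ in absolute value.

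\emph{Fixed $r$.} Here $\sigma\asymp1/m$ and $\omega(\delta)\asymp m^{\delta-D}$, and $\delta$ has finitely many possible values. The bound $\Delta_k\ll\omega$ follows from \eqref{count} and \eqref{diff} by downward induction on $\delta$, starting from \eqref{base}.

If $r\in\{3,4\}$, then $D=r-1$. Condition \eqref{H} then says that $\Gamma(u)=o(\omega(d(u)))$ whenever $d(u)\ge k$. These are exactly the excesses not covered by \eqref{diff}. So the same induction gives $\Delta_k=o(\omega)$.

\emph{The case $r\to\infty$.} Suppose that $M=\max_\delta\Delta_k(\delta)/\omega(\delta)$ tends to infinity along a subsequence. Let the maximum be attained by a pair $u_0,u_0'$ of excess $\delta_0$. By \eqref{base}, $\delta_0<K$. For fixed $i$, obtain $u_i$ and $u_i'$ by replacing $2i$ parts equal to $1$ by $i$ parts equal to $2$. Along a further subsequence the limits
$$x_i=\lim\frac{\Gamma(u_i)-\Gamma(u_i')}{M\omega(\delta_0+i)}$$
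exist, with $|x_i|\le1=|x_0|$. We claim that
\begin{equation}\label{poisson}
\sum_{j\ge0}\frac{800^j}{j!}x_{i+j}=0\qquad(i\ge0).
\end{equation}
If $\delta_0+i\ge K$ infinitely often, every term vanishes by \eqref{base}.

Otherwise apply \eqref{diff} to $u_i,u_i'$ and divide by $M\omega(\delta_0+i)$. The right side tends to $0$; for $k=r$ this follows from \eqref{tail} and the case $k=r-1$. On the left we have $s(v)=r+O(\sqrt r)$. So for fixed $j$,
$$N_{r,j}/N_{r,0}=(1+o(1))(2\sigma)^j/j!.$$
For all but a fraction $o(1)$ of these $N_{r,j}$ vectors $b$, the surplus units fall on distinct coordinates and avoid the at most $2K$ coordinates where $v$ or $v'$ has a part larger than $1$. For such $b$ the vectors $v+b$ and $v'+b$ have the types of $u_{i+j}$ and $u'_{i+j}$. Since $2\sigma\theta=800$, the terms with $j$ surplus units contribute $800^jx_{i+j}/j!$ in the limit. The terms with $j\ge J$ are controlled by \eqref{count} and \eqref{tail}. This proves \eqref{poisson}.

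Now \eqref{poisson} says that $e^{800T}x=0$, where $T$ is the shift on $\ell^\infty$. This operator is invertible, so $x=0$. That contradicts $|x_0|=1$.
\end{proof}

\subsection{Conditional means and the variance}

\begin{lemma}\label{lem:z}
Let $v^+$ have the same signs as $v$, with $\Norm{v^+}=\Norm v+1$. Then
\begin{align*}
z(v)&=d(v)+r+O\bigl(mR_3(d(v)+1)\bigr)&&(\Norm v=r),\\
z(v)&=d(v)+r-\pi(v^+)+O\bigl(rR_3(d(v)+1)\bigr)&&(\Norm v=r+1).
\end{align*}
\end{lemma}

\begin{proof}
Put $I_k=\sum_{b\in E_{k+1}(v)}d(b)\gamma(v+b)$. By \eqref{gamma}, $z(v)-d(v)$ equals $I_r$ in the first case and $I_{r-1}+I_r$ in the second.

Compare $I_k$ with $J_k=k\sum_{b\in E_k(v)}\gamma(v^++b)$. By \eqref{pattern}, the vectors $b$ with a given sign pattern carry the same total weight in the two sums. The corresponding arguments of $\gamma$ all have the same norm and the same excess. So \eqref{count} gives
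$$|I_k-J_k|\le rR_3(d(v)+1)$$
in the second case. In the first case the normalization of $\Gamma$ gives an extra factor $P_r/P_{r-1}=m/r$.

Finally, $J_r=r$ in the first case by \eqref{t1}. In the second, \eqref{t2} gives
$$J_{r-1}+J_r=(r-1)\pi(v^+)+r(1-\pi(v^+)).\qedhere$$
\end{proof}

Let $\mu$ and $\mu_2$ be the averages of $d$ and $d^2$ over $S_r$. The case $v=0$ of \eqref{count} shows that
\begin{equation}\label{mu}
\mu\asymp\sigma,\qquad\mu_2=\mu+O(\sigma^2).
\end{equation}
Write $\EE_\partial F=\EE(F(0)\mid0\in\partial)=[F\one_\partial]/|S_r|$.

\begin{proposition}\label{prop:tests}
{\rm(i)} If $a$ is bounded and $a\le r-2$, then $rR_3(a+1)\gg1/m$.

{\rm(ii)} We always have
$$0\le\EE_\partial Q\le r-a(r+1-a)+(r+1-2a)\mu+\mu_2+O(r^2R_6(2)).$$
\end{proposition}

\begin{proof}
(i) Take $v\in S_{r+1}$ of type $(a+1,1,\dots,1)$ and $v^+$ of type $(a+2,1,\dots,1)$. By Lemmas \ref{lem:cong}(i) and \ref{lem:z} it suffices to show that $\pi(v^+)\gg1/m$.

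Delete a part $1$ from $v^+$, obtaining $v^0\in S_{r+1}$ with $s=r-a\ge2$ parts. For every unit vector $\eps$ outside the support of $v^0$,
$$\pi(v^+)=\pi(v^0+\eps)=\sum_{b\in E_r(v^0),\ b\cdot\eps>0}\gamma(v^0+b).$$
Summing over $\eps$ and using \eqref{t1}, we get $m\pi(v^+)\ge1-\sum'\gamma(v^0+b)$. Here $\sum'$ runs over the at most $4^r$ vectors $b\in E_r(v^0)$ supported within the support of $v^0$. For these $b$, the $t=\lfloor s/2\rfloor\ge1$ smallest parts of $v^0+b$ have sum at most $r$. By Lemma \ref{lem:apriori}, $\sum'\ll4^r(r/m)^t=o(1)$.

(ii) By \eqref{pairing} and \eqref{shift},
$$\EE_\partial Z=r+\mu,\qquad \EE_\partial Z^2=\frac1{|S_r|}\sum_{v\in S_r\cup S_{r+1}}d(v)z(v).$$
Insert Lemma \ref{lem:z} and discard the term $-\pi(v^+)\le0$. By \eqref{shift} the main terms add up to $\mu_2+r\mu+r(\mu+1+r)$. By \eqref{shift} and \eqref{count} the errors are
$$\ll(m\sigma+r^2)\sum_{i\ge0}\frac{(3\sigma)^i}{i!}R_3(i+2)=2r^2R_6(2).$$
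So $Y=Z-r$ satisfies $\EE_\partial Y=\mu$ and $\EE_\partial Y^2\le r+\mu_2+O(r^2R_6(2))$. It remains to note that $Q=Y^2+(r+1-2a)Y-a(r+1-a)$.
\end{proof}

\subsection{The radii three and four}

\begin{lemma}\label{lem:H}
Condition \eqref{H} holds if $r=3$. It also holds if $r=4$ and $a\in\{1,4\}$.
\end{lemma}

\begin{proof}
Let $u$ be as in \eqref{H}; we may assume $s(u)\ge3$. Lemma \ref{lem:apriori} gives $\gamma(u)\ll m^{2-s(u)}$ if the two largest parts have sum at least $\Norm u-r$. It gives the same bound if all but at most two parts equal $2$. For $r=3$ this covers every type. For $r=4$ it leaves only the types
\begin{equation}\label{types}
(2,2,2,1,1,1)\quad\text{and}\quad(3,2,2,1,1,1).
\end{equation}

Let $r=4$ and $a\in\{1,4\}$. Then $K=3$ and $a(r+1-a)=r$. So Propositions \ref{prop:osc} and \ref{prop:tests}(ii) give $\EE_\partial Q\ll1/m$.

Let $\mathcal V$ be the set of vectors of type $(2,2)$ or $(3,2)$, and let $W=\one_{\mathcal V}f$. This function is supported on $\partial$, and $\EE_\partial W\ll m^{-2}$.

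Suppose that $v,v'\in\mathcal V$ are distinct and $\gamma(v-v')\ne0$. Then $\Norm{v-v'}\ge9$, so no cancellation occurs in $v-v'$. There are $O(m^s)$ such pairs with $s(v-v')=s$, where $2\le s\le4$. The $s-2$ smallest parts of $v-v'$ have sum at most $4$, so $\gamma(v-v')\ll m^{2-s}$. By \eqref{pairing}, $\EE_\partial W^2\ll m^{-2}$.

Since $Z\ll1+\sqrt Q$ on $\partial$, the Cauchy--Schwarz inequality gives
$$\EE_\partial(WZ)\ll m^{-3/2}.$$
Each type $u$ in \eqref{types} is the disjoint union of a type from $\mathcal V$ and the type $(2,1,1,1)$. So \eqref{pairing} gives $\EE_\partial(WZ)\gg m^{-4}m^6\gamma(u)$. Thus $\gamma(u)\ll m^{-7/2}=o(m^{-3})$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

In view of Proposition \ref{prop:large} and Theorem \ref{th:two}, it suffices to show that our sequence cannot exist.

\emph{The case $r\to\infty$.} For bounded $\delta$, Proposition \ref{prop:osc} gives $R_\lambda(\delta)\ll m^{-3}$. Indeed, if $r\ge m^{1/4}$, then $\theta\ge2$ and $K\ge m^{1/8}-1$. If $r<m^{1/4}$, then $\theta\ge\sqrt m$, and $K\to\infty$. By Proposition \ref{prop:tests}(ii) and \eqref{mu},
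$$a(r+1-a)\le r+\bigl(r-2a+O(1)\bigr)\mu.$$
If $a>3r/4$, the left side is at least $r$ and the right side is less than $r$. So $a\le3r/4$, and the inequality then shows that $a$ is bounded. This contradicts Proposition \ref{prop:tests}(i).

\emph{Fixed $r$.} We may assume that $a$ is fixed too. Proposition \ref{prop:osc} gives
$$R_\lambda(1)=o(1/m),\qquad R_\lambda(2)=o(1).$$
For $r\ge4$ this is because $K\ge3$, and for $r=3$ we use Lemma \ref{lem:H}. So Proposition \ref{prop:tests}(i) excludes $a=0$. Part (ii) gives $a(r+1-a)\le r$, so $a\in\{1,r\}$.

Then $m\equiv\mp1\pmod{r+1}$. As $m$ is even, so is $r$. It follows that
$$R_\lambda(2)=o(1/m).$$
For $r\ge6$ this is because $K\ge4$, and for $r=4$ we use Lemma \ref{lem:H}. Now Proposition \ref{prop:tests}(i) excludes $a=1$. For $a=r$, part (ii) and \eqref{mu} give
$$0\le-(r-2)\mu+o(1/m),$$
which is false because $\mu\asymp1/m$. \qed

\section{Codes of radius two}\label{sec:two}

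For a lattice code, Leung and Zhou \cite{LZ} study two products in the group ring of $\ZZ^n/C$, one modulo $3$ and one modulo $5$. We use the same two products. Their counting in a finite group is replaced by \eqref{pairing} and Lemma \ref{lem:dil}.

Let $r=2$ and $m\ge6$. By \cite{H1} we may assume that $m\ne8$.

\subsection{Moments and congruences}

Let $X_k$ be the indicator function of $\{0\}\cup\{k\eps:\eps\in S_1\}$. Products of the $X_k$ are convolutions, and scalars in such expressions are multiples of the identity. Put $\ip P=\sum_uP(u)\gamma(u)$. For even $P,P'$, formula \eqref{pairing} reads $[Pf\cdot P'f]=\ip{PP'}$.

We have $2\cdot\one_{B_2}=X_1^2+X_2-m$ and $2N=(m+1)^2+1$. So $N$ is prime to $6$, and also to $5$ if $5\mid m$. For $k$ prime to $N$, Lemma \ref{lem:dil} shows that $X_kf$ takes only the values $0$ and $1$, that $\ip{X_k}=\ip{X_kX_{2k}}=1$, and that
\begin{equation}\label{quad}
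X_k^2f=2+(m-X_{2k})f,\qquad \ip{X_k^2P}=2\sum_uP(u)+m\ip P-\ip{X_{2k}P}.
\end{equation}

Define
$$g=X_1f,\quad h=X_3f,\quad h'=X_5f,\quad U=X_1X_2f,\quad U'=X_1X_4f,$$
and put $\alpha=\ip{X_1X_4}$, $\alpha'=\ip{X_2X_8}$. Both numbers lie in $[1,m+1]$. Repeated use of \eqref{quad}, together with \eqref{gamma}, gives
\begin{equation}\label{moments}
\begin{gathered}
{[g]}=[h]=[h']=m+1,\qquad [U]=[U']=(m+1)^2,\qquad [gh]=1,\\
[gU]=2m+1,\qquad[gU']=3m+1,\qquad[fU']=\alpha,\\
[U^2]=3m^2+2m+1,\quad[UU']=2m^2+3m+1,\quad[U'^2]=3m^2+2m+\alpha'.
\end{gathered}
\end{equation}
Expand $X_1^3f$ and $X_1^5f$ by \eqref{quad}, and use $X_1^p\equiv X_p\pmod p$. This gives
\begin{align}
U+h&\equiv2(m+1)+mg\pmod3,\label{mod3}\\
U'+h'&\equiv2(m+1)^3+(m^2+m)g-2mU\pmod5.\label{mod5}
\end{align}

On $C$ we have $g=h=U=1$. At distance $1$ from $C$ we have $g=1$, $h=0$ and $U=2$. At any other point $x$, the value $U(x)$ is the number of codewords $c$ for which $c-x$ has type $(2)$, $(3)$ or $(2,1)$.

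\subsection{Dimensions divisible by three or five}

\emph{Suppose that $3\mid m$.} By \eqref{mod3}, $V=U+h-2\ge0$. By \eqref{moments},
$$[V]=m,\qquad[(U-h)V]=m^2-m.$$
So $U(x)\ge m-1$ at some point $x$, necessarily with $g(x)=0$. The codewords counted by $U(x)$ cover disjoint sets of neighbours of $x$. Those of type $(2,1)$ cover two each. There is at most one of type $(2)$ and, as $h\le1$, at most one of type $(3)$; these cover one each. Hence $U(x)\le m/2+1<m-1$, a contradiction.

\emph{Suppose that $5\mid m$.} Now $h'\le1$ and $U'=X_4g\le m+1$. By \eqref{mod5}, $V=U'+h'-2$ takes values in $\{0,5,\dots,m\}$. By \eqref{moments},
$$[V]=m,\qquad[fV]=\alpha-1,\qquad[(m-U'+h')V]=m+1-\alpha'.$$
The factor $m-U'+h'$ is $0$ where $V=m$, and at least $3$ elsewhere. So $\rho=[V\one_{\{V<m\}}]$ satisfies $3\rho\le m+1-\alpha'$.

If $V(x)=m$, then $g=1$ at $x$ and at every $x+4\eps$. This forces $x\in C$. Indeed, if $x=c+\eps$ with $c\in C$, then $g(x-4\eps)=g(c-3\eps)=0$. Hence $\alpha-1\ge m-\rho$, and
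$$3(m+1-\alpha)\le3\rho\le m+1-\alpha'.$$
But $\alpha'$ is the value of $\alpha$ for the code $\{x:2x\in C\}$. We may therefore iterate the inequality. All the quantities $m+1-\alpha$ lie in $[0,m]$, so $\alpha=\alpha'=m+1$ and $\rho=0$. Thus $V=mf$.

The equality $[g\cdot X_4f]=\alpha=m+1$ shows that $X_4f=g$. By \eqref{quad}, $U'=X_1^2f=2+mf-X_2f$, and therefore $h'=X_2f$.

Take $c\in C$ and $\eps\in S_1$. Since $g(c+4\eps)=1$, there is a codeword $c+4\eps+\eps'$ with $\eps'\in B_1$. The minimum distance excludes $\eps'=0$ and $\eps'=-\eps$, while $h'(c)\le1$ excludes $\eps'=\eps$. So $c+5\eps$ differs from this codeword by a vector of type $(1,1)$. Hence $X_2f(c+5\eps)=0$. But $h'(c+5\eps)=1$, a contradiction.

\subsection{The remaining dimensions}

Now let $m$ be prime to $15$, so that $m\ge14$. Put
$$H=\{h=1\}\setminus C,\qquad G_j=\{g=h=0,\ U=j\}.$$
These sets partition $\{g=0\}$. We have $[\one_H]=m$ and $\sum_j[\one_{G_j}]=(m^2-2m)/2$. Write $t_H=[U'\one_H]$ and $t_j=[U'\one_{G_j}]$.

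Since $U'(c+3\eps)\ge1$ for $c\in C$, we have $t_H\ge m$. Since $h'\ge f$, we have $[(1-f)h']\le m$. Also $U=2-f$ on $\{g=1\}$, so \eqref{moments} gives
\begin{equation}\label{off}
[(1-g)U']=m^2-m,\qquad[(1-g)UU']=2m^2-3m-1+\alpha.
\end{equation}
By \eqref{mod5}, the residues of $U'+h'$ modulo $5$ are as follows.
$$\begin{array}{c|cccc}
m\bmod5&G_0&G_1&G_3&G_4\\\hline
1&1&4&0&3\\
2&4&0&2&3\\
3&3&2&0&4\\
4&0&2&1&3
\end{array}$$

\emph{Suppose that $m\equiv1\pmod3$.} By \eqref{mod3}, $V=U+h-g$ takes values in $\{1,4,7,\dots\}$. So $(V-1-2h)(V-4)\ge0$. By \eqref{moments},
$$[(V-1-2h)(V-4)]=6,$$
and the codewords alone contribute $6$. Hence the product vanishes off $C$. This means that $U=3$ on $H$ and that only $G_1$ and $G_4$ occur. The value of $[U]$ then gives $[\one_{G_4}]=(m^2-4m)/6$.

By \eqref{off}, $2t_H+3t_4=m^2-2m-1+\alpha$, so $t_4\le m^2/3-m$. On $G_4$ the table gives $U'+h'\ge3$. Thus
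$$(m^2-4m)/2\le t_4+m\le m^2/3,$$
and $m\le12$, a contradiction.

\emph{Suppose that $m\equiv2\pmod3$.} By \eqref{mod3}, $V=U+h+g$ takes values in $\{0,3,6,\dots\}$. The product $(U-h)(V-3)$ is zero for $V\le3$ and positive otherwise. By \eqref{moments}, $[(U-h)(V-3)]=0$, so $V\le3$. Hence $U=2$ on $H$, and only $G_0$ and $G_3$ occur. From the value of $[U]$ and from \eqref{off},
\begin{align*}
[\one_{G_0}]&=(m^2-2m)/6,&3t_0&=m^2+1-\alpha-t_H,\\
[\one_{G_3}]&=(m^2-2m)/3,&3t_3&=2m^2-3m-1+\alpha-2t_H.
\end{align*}

If $m\equiv2$ or $3\pmod5$, then $U'+h'\ge3$ on $G_0$. So $(m^2-2m)/2\le(m^2-m)/3+m$, and $m\le10$, a contradiction.

For $m\equiv1$ or $4\pmod5$ we use the following inequalities for nonnegative integers:
$$U'(U'-1)\ge\begin{cases}
4U'-4h'&\text{if }U'+h'\equiv0\pmod5,\\
6U'-6-4h'&\text{if }U'+h'\equiv1\pmod5,\\
\frac{16}3U'-10&\text{always}.
\end{cases}$$
Apply the first two on $G_0$ and $G_3$, as the table dictates, and the third on $H$. For $m\equiv4\pmod5$ we obtain
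$$[U'(U'-1)]\ge4t_0+6t_3-2(m^2-2m)+\tfrac{16}3t_H-14m\ge\tfrac{10}3m^2-16m.$$
For $m\equiv1\pmod5$ we obtain
$$[U'(U'-1)]\ge6t_0+4t_3-(m^2-2m)+\tfrac{16}3t_H-14m\ge\tfrac{11}3m^2-\tfrac{50}3m.$$
But \eqref{moments} gives $[U'(U'-1)]=2m^2-1+\alpha'\le2m^2+m$. In both cases $m\le12$, a contradiction. This proves Theorem \ref{th:two}. \qed

\end{document}
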